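\documentclass[12pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\againname}{}
\newtheorem*{againinner}{\againname}
\newenvironment{again}[1]
 {\renewcommand{\againname}{Theorem~\ref{#1}}\begin{againinner}}
 {\end{againinner}}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Ind}{Ind}

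\title[Local unfolding and the type I property]
{Local Unfolding and the Type I Property for Algebraic Groups
over Local Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a local field of characteristic $p>0$. We prove that $G(F)$ is of
type~I for every algebraic group $G$ over $F$, with no restriction on $p$.
This is the positive characteristic counterpart of theorems of Dixmier and of
Bekka--Echterhoff. We also prove that the irreducible unitary representations
of a unipotent group over $F$ are admissible.

The proof is a local unfolding by successive Fourier transforms along normal
vector subgroups. The stabilizers that occur are not algebraic subgroups, and
the characters that occur need not come from algebraic homomorphisms. We
construct a class of central extensions, defined by residues over
$(\bZ/p^m)((t))$, which is preserved by unfolding after Weil restriction along
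Frobenius. The process ends at an extension of a quasi-reductive group by a
Heisenberg group.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a local field and let $G$ be an algebraic group over $F$. Spectral
theory on $G(F)$ and on its homogeneous spaces rests on writing a unitary
representation $\Pi$ as
\begin{equation}\label{eq:plancherel}
 \Pi\simeq\int_{\widehat{G(F)}}^{\oplus}
 \mathcal M(\pi)\,\widehat\otimes\,\pi\;d\mu(\pi).
\end{equation}
Here $\widehat{G(F)}$ is the unitary dual, and one wants the class of $\mu$ and
the multiplicities $\dim\mathcal M(\pi)$ to be determined by $\Pi$. The
condition which guarantees this is that $G(F)$ be of \emph{type~I}: every
unitary representation generates a von Neumann algebra of type~I. For a group
that is not of type~I, decompositions into irreducibles are not unique and the
unitary dual is not a standard Borel space \cite{Dix77,BH}.

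In characteristic zero, the type~I property is known for all linear algebraic
groups. The Archimedean case is due to Dixmier \cite{Dix57}. Bernstein
\cite{Ber} treated reductive groups over non-Archimedean fields, and Bekka and
Echterhoff \cite{BE} proved the general $p$-adic case.

The case of positive characteristic is left open in \cite{BE}, and as far as we
know it has been settled only for special classes of groups. Bernstein's
theorem holds in every characteristic, and Solleveld \cite{Sol} extended it to
quasi-reductive groups. For unipotent groups, Kirillov theory is available when
$p$ is large compared with the nilpotency class \cite{EK}. Caprace and Carter
\cite{CC} studied two-step nilpotent groups. They obtained the type~I property
when the commutator map is $F$-bilinear, and for the unipotent radicals of
minimal parabolic subgroups in rank one. Certain groups with a Levi
decomposition, among them the Jacobi group, are analyzed in \cite{ELN} in
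connection with the Baum--Connes conjecture. In this paper we treat all
algebraic groups over all local fields of positive characteristic.

Our starting point is the local unfolding of \cite[\S9.5]{SV}, in the iterated
form used by Mukherjee \cite[\S3]{Muk} to decompose
$L^2(\mathrm{Sp}_{2n}\backslash\mathrm{GL}_{2n+1})$. There a Fourier transform
along a vector group replaces a pair, consisting of a subgroup and a character,
by a pair attached to the stabilizer of a character of the vector group. The
argument succeeds because the pairs belong to a family which reproduces itself,
and because an invariant drops at each step. We look for such a family and such
an invariant for an arbitrary algebraic group, keeping all the orbits of
characters and not only an open one. The mechanism behind each step is Mackey's
analysis of normal subgroups \cite{Mac}, which also underlies the theory in
characteristic zero \cite{Duf,BE}.

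Three difficulties arise in characteristic $p$. First, stabilizers are not
algebraic. Let $F=\bF_p((t))$, and let $s\in\Ga$ act on $\Ga^2$ by
$(x,y)\mapsto(x,y+sx^p)$. The character of $F^2$ given by the constant term of
$y$ has stabilizer
\[
 tF^p+t^2F^p+\cdots+t^{p-1}F^p\subset F.
\]
This proper subgroup is Zariski dense. It is algebraic over $F^p$, but of
dimension $p-1$, so induction on dimension is not available. Second, there is
no exponential map. One meets characters of order $p^m$, defined on groups that
are commutative only modulo the kernel of an earlier character. Third, there is
no Levi decomposition, and the quotient by the split unipotent radical need not
be reductive.

\subsection{Main results}
Our first result answers the question above.

\begin{thm}\label{thm:main}
Let $F$ be a local field of characteristic $p>0$ and let $G$ be a group scheme
of finite type over $F$. Then $G(F)$ is of type~I.
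\end{thm}

With \cite{Dix57,BE}, it follows that linear algebraic groups over every local
field are of type~I. In particular, $L^2(H\backslash G(F),\chi)$ has an
essentially unique decomposition \eqref{eq:plancherel} for every closed
subgroup $H$ and every unitary character $\chi$ of $H$. For unipotent groups we
prove more.

\begin{thm}\label{thm:unipotent}
Let $F$ be a local field of characteristic $p>0$ and let $G$ be a unipotent
algebraic group over $F$. Then every irreducible unitary representation of
$G(F)$ is admissible. Equivalently, $G(F)$ is a CCR group.
\end{thm}

Both theorems reduce to $F=\bF_p((t))$, and we prove them for a class of
central extensions. Put $\bT=\mathbb R/\bZ$. In Section~\ref{sec:phases} we
define a group of locally constant functions $X(F)\to\bT$, called
\emph{phases}, on every affine variety $X$. A \emph{twisted group} is a pair
$(G,\omega)$, where $G$ is a smooth affine group with Zariski dense rational
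points and $\omega$ is a normalized $2$-cocycle on $G(F)$ which is a phase on
$G\times G$. It defines a central extension
\[
 \wt G=G(F)\times\bT,\qquad (g,z)(h,w)=(gh,\,z+w+\omega(g,h)).
\]
A tilde over a subgroup denotes the preimage in $\wt G$ of its rational points.
A representation is \emph{genuine} if $z\in\bT$ acts by $e^{2\pi iz}$. We write
$G^{[r]}$ for the Weil restriction of $G$ along the $r$-th power of Frobenius,
so that $G^{[r]}(F)=G(F)$. The next theorem says that twisted groups form a
family which reproduces itself.

\begin{thm}\label{thm:unfolding}
Let $(G,\omega)$ be a twisted group, let $V\simeq\Ga^n$ be a normal subgroup of
$G$ such that $\wt V$ is commutative, and let $\chi$ be a genuine character of
$\wt V$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item The $G(F)$-orbit of $\chi$ is locally closed. It is closed if $G$ is
unipotent.
\item The stabilizer of $\chi$ is $H(F)$ for a smooth subgroup $H$ of some
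$G^{[r]}$ containing $V^{[r]}$.
\item The group $\wt H/\ker\chi$ is the central extension defined by a twisted
group $(H/V^{[r]},\omega_\chi)$.
\end{enumerate}
\end{thm}

Iterating this step leads to the following statement. Its case $\omega=0$ is
Theorem~\ref{thm:main} for affine groups.

\begin{thm}\label{thm:twisted}
For every twisted group $(G,\omega)$, all genuine unitary representations of
$\wt G$ are of type~I.
\end{thm}

Here is an outline of the proofs. The main new ingredients are two properties
of phases. A family of characters of $F^n$ which is given by a phase depends
algebraically on its parameter after Weil restriction
(Corollary~\ref{cor:linear}). A continuous function on $F^n$ whose coboundary
is a phase is itself a phase (Proposition~\ref{prp:integration}). Together they
give Theorem~\ref{thm:unfolding}. The definition of phases is modeled on the
Schmid--Witt residue formula, and the tower of Weil restrictions is Kato's
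relative perfection \cite{Kato}.

In place of the dimension we use two invariants: the dimension of the maximal
reductive quotient over $\overline F$, and the length of the lower $p$-central
series of the split unipotent radical. Unfolding lowers this pair
lexicographically until the radical is a Heisenberg group with compact center.
The Stone--von Neumann theorem removes that radical; the closed image condition
needed for this goes back to \cite{BK} and is also the basis of \cite{CC}. What
remains is a central extension of a subgroup of finite index in a
quasi-reductive group. For this we adapt the argument of Jacquet and Bernstein
\cite{Ber,BZ}, using the structure theory of \cite{Sol}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the results on algebraic groups and unitary
representations that we use. Section~\ref{sec:phases} develops the theory of
phases. Section~\ref{sec:unfolding} proves Theorem~\ref{thm:unfolding} and
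shows that unfolding terminates. Section~\ref{sec:typeI} treats the last stage
and deduces Theorems~\ref{thm:twisted}, \ref{thm:main} and~\ref{thm:unipotent}.
Appendix~\ref{app} contains the argument for quasi-reductive groups.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
A local field of characteristic $p$ is a finite separable extension of
$\bF_p((t))$. Weil restriction along this extension preserves unipotence and
the topological group of rational points. From now on we therefore take
\[
 F=\bF_p((t)),\qquad \cO=\bF_p[[t]].
\]
Characters are continuous homomorphisms to $\bT$. We write $\ct$ for the
constant term of a Laurent series and put $\psi(x)=p^{-1}\ct(x)$ for $x\in F$.
The pairing $\psi(\sum c_ix_i)$ identifies $F^n$ with its dual. Locally compact
groups are second countable, and Hilbert spaces are separable.

An \emph{$F$-group} is a smooth affine group scheme $G$ over $F$ in which
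$G(F)$ is Zariski dense. Density is automatic for connected $G$, since $G(F)$
is a manifold of dimension $\dim G$. If $G$ is any affine group scheme of
finite type, the Zariski closure of a subgroup of $G(F)$ is an $F$-group.

We use the following theorem on orbits; see \cite[\S6.15 and Appendix]{BZ} and
\cite[Th\'eor\`eme~1.2]{GGM}. Its last assertion also uses the
Kostant--Rosenlicht theorem.

\begin{prp}\label{prp:orbits}
Let a group scheme $G$ of finite type over $F$ act on a variety $X$. Then the
$G(F)$-orbits in $X(F)$ are locally closed. They are closed if $G$ is unipotent
and $X$ is affine.
\end{prp}

A locally closed subgroup is closed. Hence a homomorphism of algebraic groups
has closed image on rational points.

\subsection{Unipotent groups}\label{ss:unipotent}
We recall some facts from \cite[Appendix~B]{CGP} and \cite[VI.1]{Oes}. A smooth
connected unipotent group is \emph{split} if it is a successive extension of
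copies of $\Ga$. Such a group is an affine space as a variety, and its torsors
over affine schemes are trivial. Quotients and extensions of split groups are
split. A commutative split group killed by $p$ is a \emph{vector group}, that
is, isomorphic to some $\Ga^n$.

Every smooth connected unipotent group $U$ has a largest split subgroup $U_s$.
It is normal, the group $U(F)/U_s(F)$ is compact, and every morphism
$\bA^n\to U$ sending $0$ to $1$ has image in $U_s$.

For an $F$-group $G$, let $U_G$ be its largest split unipotent normal subgroup.
This is the largest split subgroup of the $F$-unipotent radical of $G^\circ$. A
connected $F$-group $Q$ is \emph{quasi-reductive} if $U_Q=1$; thus
$G^\circ/U_G$ is quasi-reductive. We define two invariants of $G$:
\begin{itemize}[leftmargin=2em]
\item $d(G)$ is the dimension of the maximal reductive quotient of
$G^\circ_{\overline F}$;
\item $\ell(G)$ is the number of nontrivial terms in the series
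$\Lambda_1=U_G(F)$, $\Lambda_{j+1}=[\Lambda_1,\Lambda_j]\,\Lambda_j^p$ of
abstract groups.
\end{itemize}
The second is finite because $U_G(F)$ is nilpotent and its exponent is a power
of $p$.

\subsection{Weil restriction along Frobenius}\label{ss:weil}
For $r\geq0$, every $x\in F$ has a unique expansion
\begin{equation}\label{eq:coordinates}
 x=\sum_{0\leq i<p^r}t^ix_i^{p^r},\qquad x_i\in F.
\end{equation}
We call the $x_i$ the \emph{coordinates of level $r$} of $x$. They define an
isomorphism of topological groups $F\simeq F^{p^r}$. For $c\in F$ we have
\begin{equation}\label{eq:adjoint}
 \psi(cx_i)=\psi(c^{p^r}t^{-i}x).
\end{equation}

Let $X$ be an affine $F$-scheme of finite type, and let $X^{[r]}$ be its Weil
restriction along the finite map $F\to F$, $c\mapsto c^{p^r}$. Then
$X^{[r]}(F)=X(F)$ as topological spaces, and $(X^{[r]})^{[s]}=X^{[r+s]}$. The
coordinates of level $r$ identify $(\bA^n)^{[r]}$ with $\bA^{np^r}$. The
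functions on $X(F)$ that are regular on $X^{[r]}$ are the polynomials in the
level $r$ coordinates of regular functions on $X$. By \eqref{eq:coordinates},
these rings increase with $r$. We denote their union by $\cR(X)$ and call its
elements \emph{quasi-regular}. Thus $\cR(X^{[r]})=\cR(X)$, and the coordinates
of a quasi-regular function are quasi-regular.

If $G$ is an $F$-group, so is $G^{[r]}$. Over $\overline F$ it is an extension
of a Frobenius twist of $G$ by a smooth connected unipotent group
\cite[\S A.5]{CGP}. If $G$ is a vector group, so is $G^{[r]}$. A subgroup of
$G(F)$ which is the zero set of finitely many quasi-regular functions equals
$H(F)$, where $H$ is its Zariski closure in $G^{[r]}$ for $r$ large.

\begin{lem}\label{lem:radical}
Let $H$ be an $F$-subgroup of $G^{[r]}$. Then $d(H)\leq d(G)$. If equality
holds, then $U_H(F)\subset U_G(F)$.
\end{lem}

\begin{proof}
We have $d(G^{[r]})=d(G)$. The identity map of $G(F)$ is induced by a
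homomorphism $G^{[r]}\to G$. The image of $U_{G^{[r]}}$ is split unipotent and
normalized by $G(F)$, so it lies in $U_G$. We may thus assume that $r=0$.

Let $\overline G$ be the maximal reductive quotient of $G^\circ_{\overline F}$.
The map $H^\circ_{\overline F}\to\overline G$ has unipotent kernel. Hence
$d(H)\leq d(G)$, with equality only if this map is surjective. In that case the
image of $U_H$ in $\overline G$ is smooth, connected, normal and unipotent, so
it is trivial. The $G(F)$-conjugates of $U_H$ then generate a smooth connected
normal subgroup of $G^\circ$, defined over $F$, with trivial image in
$\overline G$. This subgroup is unipotent. So $U_H$ lies in the $F$-unipotent
radical of $G^\circ$, and being split it lies in $U_G$.
\end{proof}

\subsection{Central extensions}
Let $E$ be a locally compact central extension by $\bT$ of a totally
disconnected group $\Gamma$.

\begin{lem}\label{lem:splitting}
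\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item There is a continuous splitting $s:K_1\to E$ over a compact open subgroup
of $\Gamma$. For every compact set $C\subset\Gamma$ there is an open subgroup
$K_2\subset K_1$ such that $c\,s(x)c^{-1}=s(cxc^{-1})$ for all $c\in C$ and
$x\in K_2$.
\item Suppose that $a\in\Gamma$ normalizes a closed subgroup $N$, and that
$a^jna^{-j}\to1$ uniformly on compact subsets of $N$ as $j\to\infty$. Then
there is a unique splitting $s_N$ over $N$ with $a^js_N(n)a^{-j}\to1$ for all
$n$. It agrees with $s$ near $1$. Its image is normalized by every element of
$\Gamma$ that normalizes $N$ and commutes with $a$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The preimage of a compact open subgroup of $\Gamma$ has a
finite-dimensional genuine representation. The associated projective
representation has an open kernel $K_1$. Over $K_1$ we obtain a genuine
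character, and its kernel gives $s$. For $K_2$ small, the map
$x\mapsto c\,s(x)c^{-1}s(cxc^{-1})^{-1}$ is a character of $K_2$ whose values
are close to $0$, uniformly in $c\in C$. Such a character is trivial.

(2) Put $s_N(n)=a^{-j}s(a^jna^{-j})a^j$ for large $j$. By (1) this does not
depend on $j$, and $j=0$ is allowed for $n$ near $1$. Two lifts of $n$ differ
by a central element, so at most one of them is contracted by $a$. This gives
uniqueness and the last assertion.
\end{proof}

We identify a compact open subgroup $K\subset K_1$ with $s(K)$. A genuine
representation $\pi$ is \emph{smooth} if every vector is fixed by some such
$K$, and \emph{admissible} if every $\pi^K$ is finite-dimensional. Two
splittings agree near $1$, so these notions do not depend on $s$.

\subsection{Mackey's theorems}
Let $E$ now be any locally compact group, and let $N$ be a closed normal
subgroup. A unitary representation is of type~I if and only if its commutant
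is. By the central decomposition, the type~I property for all genuine
representations of a central extension can be tested on genuine factor
representations. We use four standard results.

\begin{enumerate}[label=(M\arabic*),leftmargin=3em]
\item Suppose that $N$ is commutative. If $N$ acts through a character $\chi$
in a representation $\tau$ of the stabilizer $E_\chi$, then $\tau$ and
$\Ind_{E_\chi}^E\tau$ have isomorphic commutants. Let $Y\subset\widehat N$ be a
closed invariant set whose orbits are locally closed. Then every factor
representation of $E$ whose $N$-spectrum lies in $Y$ is induced in this way
from some $\chi\in Y$, and the orbit of $\chi$ is homeomorphic to $E/E_\chi$
\cite{Mac,Gli}.

\item Let $\rho$ be an irreducible representation of $N$ whose class is fixed
by $E$. Consider the group of pairs $(g,T)$, where $g\in E$ and $T$ is a
unitary operator with $T\rho(n)T^{-1}=\rho(gng^{-1})$. Its quotient $E^\rho$ by
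$\{(n,\rho(n)):n\in N\}$ is a locally compact central extension of $E/N$ by
$\bT$, embedded by $z\mapsto(1,e^{-2\pi iz})$. A representation of $E$ which
restricts to a multiple of $\rho$ has the form $g\mapsto T\otimes\tau(g,T)$.
Here $\tau$ is a genuine representation of $E^\rho$ with the same commutant
\cite[\S8]{Mac}.

\item Let $E$ be a central extension of a locally compact abelian group $L$ by
$\bT$, and suppose that the commutator induces an isomorphism
$L\to\widehat L$. Then $E$ has a unique irreducible genuine representation, and
every genuine representation is a multiple of it. It is admissible if $L$ is
totally disconnected. This is the Stone--von Neumann--Mackey theorem; see
\cite{BK}.

\item If $E/N$ is compact and $\pi|_N$ is of type~I, then $\pi$ is of type~I.
Indeed, averaging over $E/N$ is a faithful normal conditional expectation from
$\pi(N)'$ onto $\pi(E)'$, and the range of such an expectation on an algebra of
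type~I is of type~I \cite{Tom}.
\end{enumerate}

\section{Phases on affine varieties}\label{sec:phases}

\subsection{Definition}
Put $B_m=(\bZ/p^m)((t))$, so that $B_1=F$. Let $\sigma$ be the endomorphism
$t\mapsto t^p$ of $B_m$. It lifts the Frobenius of $F$, and
\begin{equation}\label{eq:ct}
 \ct(\sigma b-b)=0,\qquad \ct(t^i\sigma b)=0\quad(p\nmid i)
\end{equation}
for all $b\in B_m$. For $x\in F$ and $0\leq j<m$, choose a lift
$\tilde x\in B_m$ and set
\[
 \tau_{m,j}(x)=p^j\,\tilde x^{\,p^{m-1-j}}\in B_m .
\]
This is independent of the lift and continuous in $x$.

Let $X$ be an affine $F$-scheme of finite type. Define $\cR_m(X)$ to be the
additive group of maps $X(F)\to B_m$ generated by
\[
 t^i\tau_{m,j}(h),\qquad i\in\bZ,\quad 0\leq j<m,\quad h\in\cR(X).
\]
Thus $\cR_1(X)=\cR(X)$, and we put $\cR_0(X)=0$. Multiplication by $p$ embeds
$B_{m-1}$ in $B_m$ and sends $\tau_{m-1,j}$ to $\tau_{m,j+1}$. Hence
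$p\cR_{m-1}(X)$ is the subgroup of $\cR_m(X)$ generated by the terms with
$j\geq1$.

\begin{lem}\label{lem:lifts}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item The group $\cR_m(X)$ is stable under $\sigma$ and under multiplication by
$t^{\pm1}$.
\item Reduction modulo $p$ maps $\cR_m(X)$ onto $\cR(X)$, with kernel
$p\cR_{m-1}(X)$.
\item Reduction modulo $p^m$ maps $\cR_{m+1}(X)$ onto $\cR_m(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from $\sigma\tau_{m,j}(h)=\tau_{m,j}(h^p)$.

The addition law for Witt vectors gives
$\tau_{m,0}(x)+\tau_{m,0}(y)=\sum_j\tau_{m,j}(S_j(x,y))$, where the $S_j$ are
integral polynomials and $S_0=x+y$. So $\tau_{m,0}$ is additive modulo
$p\cR_{m-1}(X)$. We also have $t^{p^{m-1}}\tau_{m,0}(h)=\tau_{m,0}(th)$. Every
element of $\cR_m(X)$ is therefore congruent modulo $p\cR_{m-1}(X)$ to a sum
\[
 \sum_{0\leq i<p^{m-1}}t^i\tau_{m,0}(h_i),\qquad h_i\in\cR(X).
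\]
The reduction of this sum is the function whose coordinates of level $m-1$ are
the $h_i$. This proves (2).

Let $I_m$ be the image in (3). Modulo $p^m$, the element $\tau_{m+1,j}(h)$ is
$\tau_{m,j}(h^p)$ for $j<m$ and zero for $j=m$. So $I_m\subset\cR_m(X)$. By
(2), $I_m$ maps onto $\cR(X)$, and it contains $pI_{m-1}$. Now (3) follows from
(2) by induction on $m$.
\end{proof}

A \emph{phase} on $X$ is a function of the form
\[
 p^{-m}\ct(h):X(F)\longrightarrow\bT,\qquad m\geq1,\quad h\in\cR_m(X).
\]
Phases are locally constant, and each is killed by a power of $p$. They form a
group, because $p\cR_{m-1}(X)\subset\cR_m(X)$. This group is $p$-divisible by
Lemma~\ref{lem:lifts}(3). Phases pull back along morphisms, and $X$ and
$X^{[r]}$ have the same phases.

\subsection{A normal form}
We call a monomial $x^\alpha$ \emph{primitive} if some $\alpha_i$ is prime to
$p$. A polynomial is primitive if all its monomials are.

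\begin{lem}\label{lem:unique}
If $P\in F[x_1,\ldots,x_n]$ is primitive and $\psi\circ P=0$ on $F^n$, then
$P=0$.
\end{lem}

\begin{proof}
Suppose that $P\neq0$. Choose positive integers $w_i$ such that the weights
$\sum w_i\alpha_i$ of the monomials of $P$ are distinct. Let $cx^\alpha$ be the
term of largest weight, and choose $j$ with $p\nmid\alpha_j$. Take
$x_i=t^{-Nw_i}$ with $N$ large, and put
\[
 \Phi(h)=\frac{P(x_1,\ldots,(1+h)x_j,\ldots,x_n)-P(x)}{cx^\alpha}.
\]
Then $\Phi\in\cO[h]$, $\Phi(0)=0$, and $\Phi'(0)\equiv\alpha_j$ modulo $t$. By
Hensel's lemma, $\Phi(t\cO)=t\cO$. Thus $P(F^n)$ contains
$P(x)+cx^\alpha t\cO$. For large $N$, the character $\psi$ is not constant on
this set.
\end{proof}

\begin{prp}\label{prp:normal}
Let $f$ be a phase on $Y\times\bA^n$ such that $pf=0$ and $f(y,0)=0$ for all
$y\in Y(F)$. Then, for some $r$,
\begin{equation}\label{eq:normal}
 f(y,x)=\psi\Bigl(\sum_{\alpha}c_\alpha(y)\,x'^{\,\alpha}\Bigr),
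 \qquad c_\alpha\in\cR(Y).
\end{equation}
Here $x'$ is the tuple of level $r$ coordinates of $x$, and the sum runs over
finitely many primitive monomials.
\end{prp}

\begin{proof}
Put $X=Y\times\bA^n$. Let $\cB\subset\cR(X)$ be the additive group generated by
the functions $g^p-g$ and $t^ig^p$, where $g\in\cR(X)$ and $p\nmid i$. Then
$\psi$ kills $\cB$.

Let $h\in\cR(X)$ satisfy $h(y,0)=0$. For large $r$ it is a polynomial in $x'$,
with coefficients in $\cR(Y)$ and no constant term. If $c\in\cR(Y)$ has level
one coordinates $c_i$, then
\[
 c\,x'^{\,p\alpha}=\sum_{0\leq i<p}t^i(c_ix'^{\,\alpha})^p
 \equiv c_0\,x'^{\,\alpha}\pmod{\cB}.
\]
Hence $h$ is congruent modulo $\cB$ to a primitive polynomial in $x'$ with
coefficients in $\cR(Y)$. If moreover $\psi\circ h=0$, then these coefficients
vanish at every $y$ by Lemma~\ref{lem:unique}, and so $h\in\cB$.

Now write $f=p^{-m}\ct(h)$, with $h\in\cR_m(X)$ and $m\geq1$ minimal.
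Subtracting $h(y,0)$, we may assume that $h(y,0)=0$. If $m=1$, we are done by
the preceding paragraph.

Suppose that $m\geq2$. The reduction $\bar h$ of $h$ modulo $p$ satisfies
$\psi\circ\bar h=p^{m-1}f=0$, so $\bar h\in\cB$. By Lemma~\ref{lem:lifts}, it
has a lift $b\in\cR_m(X)$ which is a sum of terms $\sigma g-g$ and
$t^i\sigma g$ with $p\nmid i$. Then $\ct(b)=0$ by \eqref{eq:ct}, and
$h-b\in p\cR_{m-1}(X)$. This contradicts the minimality of $m$.
\end{proof}

\begin{cor}\label{cor:linear}
Let $f$ be a phase on $Y\times\bA^n$ such that $f(y,\cdot)$ is a character of
$F^n$ for every $y$. Then
\[
 f(y,x)=\psi\bigl(c_1(y)x_1+\cdots+c_n(y)x_n\bigr),\qquad c_i\in\cR(Y).
\]
\end{cor}

\begin{proof}
Proposition~\ref{prp:normal} applies to $f$. For fixed $y$, the character
$f(y,\cdot)$ is also the composite of $\psi$ with a linear form in $x'$. By
Lemma~\ref{lem:unique}, only the linear terms in \eqref{eq:normal} are nonzero.
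We return to the variables $x$ by \eqref{eq:adjoint}.
\end{proof}

\subsection{Integration of symmetric cocycles}
For a function $f$ on $F^n$, put
\[
 \Delta f(x,y)=f(x+y)-f(x)-f(y).
\]
The next result is the reason for allowing $m>1$ in the definition of phases.

\begin{prp}\label{prp:integration}
Let $f:F^n\to\bT$ be continuous. If $\Delta f$ is a phase, then $f$ is a phase.
\end{prp}

\begin{proof}
We have $f(0)=-\Delta f(0,0)$ and
\[
 pf(x)=f(0)-\sum_{j=1}^{p-1}\Delta f(jx,x).
\]
So $pf$ is a phase. By $p$-divisibility, we may subtract a phase from $f$ and
assume that $pf=0$ and $f(0)=0$.

Apply Proposition~\ref{prp:normal} to $\Delta f$, with $Y$ a point. Passing to
coordinates of level $r$, which is an additive change of variables, we may
assume that $\Delta f=\psi\circ P$ for a primitive polynomial $P$. Let
$e_1,\ldots,e_n$ be the standard basis. The function $f(x)-\sum_if(x_ie_i)$ is
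a sum of pullbacks of $\Delta f$, hence a phase. It therefore suffices to treat
each coordinate axis. Thus we may assume that $n=1$ and that $P\in F[x,y]$ is
primitive.

The polynomials
\[
 P(x,y)-P(y,x),\qquad P(x,y)+P(x+y,z)-P(y,z)-P(x,y+z)
\]
are killed by $\psi$. Both are primitive. For example, if all exponents of a
monomial in $(x+y)^az^b$ are divisible by $p$, then so are $a$ and $b$. By
Lemma~\ref{lem:unique} both polynomials vanish, so $P$ is a symmetric
polynomial cocycle. By Lazard's lemma \cite[Lemme~3]{Laz}, $P$ is an $F$-linear
combination of the polynomials
\[
 (x+y)^d-x^d-y^d
 \qquad\text{and}\qquad
 C(x^{p^j},y^{p^j}),\quad\text{where }
 C(x,y)=\frac{(x+y)^p-x^p-y^p}{p}.
\]

A term of the first kind, with coefficient $c$, contributes the coboundary of
the phase $\psi(cx^d)$. For a term of the second kind, let $c_i$ be the level
one coordinates of its coefficient $c$. Then
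$\tilde c=\sum_it^i\tau_{2,0}(c_i)$ lifts $c$ to $B_2$, and
\[
 g(x)=p^{-2}\ct\bigl(\tilde c\,\tau_{2,0}(x^{p^j})\bigr)
     =p^{-2}\ct\Bigl(\sum_it^i\tau_{2,0}(c_ix^{p^j})\Bigr)
\]
is a phase with $\Delta g=\psi\bigl(c\,C(x^{p^j},y^{p^j})\bigr)$. Consequently
$f$ differs from a phase by a character of $F$. Every such character is a
phase.
\end{proof}

\section{Local unfolding and the reduction to Heisenberg groups}
\label{sec:unfolding}

\subsection{One step of the unfolding}

\begin{again}{thm:unfolding}
Let $(G,\omega)$ be a twisted group, let $V\simeq\Ga^n$ be a normal subgroup of
$G$ such that $\wt V$ is commutative, and let $\chi$ be a genuine character of
$\wt V$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item The $G(F)$-orbit of $\chi$ is locally closed. It is closed if $G$ is
unipotent.
\item The stabilizer of $\chi$ is $H(F)$ for a smooth subgroup $H$ of some
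$G^{[r]}$ containing $V^{[r]}$.
\item The group $\wt H/\ker\chi$ is the central extension defined by a twisted
group $(H/V^{[r]},\omega_\chi)$.
\end{enumerate}
\end{again}

\begin{proof}
Write $\chi(v,z)=z+f(v)$. Then $\Delta f=-\omega|_{V\times V}$, so $f$ is a
phase by Proposition~\ref{prp:integration}. The genuine characters of $\wt V$
form a torsor under the dual $\widehat V\simeq F^n$ of $V(F)$. Put
$c(g)=g\chi-\chi\in\widehat V$. Explicitly,
\[
 c(g)(v)=f(g^{-1}vg)-f(v)+\omega(v,g)-\omega(g,g^{-1}vg).
\]
This is a phase on $G\times V$. By Corollary~\ref{cor:linear}, the components
of $c:G(F)\to F^n$ are quasi-regular. The stabilizer of $\chi$ is their zero
set, and it contains $V(F)$. By \S\ref{ss:weil}, this proves (2), with $H$ an
$F$-group.

The action of $G(F)$ on $\widehat V$ need not be algebraic, so for (1) we cover
it by an algebraic action. Let $W\subset F[V]$ be the span of the
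$G(F)$-translates of the coordinate functions. It is a finite-dimensional
rational $G$-module consisting of additive polynomials. The homomorphism
\[
 \kappa:W\longrightarrow\widehat V,\qquad \kappa(w)=\psi\circ w,
\]
is $G(F)$-equivariant, and its components are quasi-regular by
Corollary~\ref{cor:linear}. The linear forms give a continuous section of
$\kappa$. Since $c(gh)=c(g)+gc(h)$, the set
\[
 \{(w,g)\in W\rtimes G(F):\kappa(w)=c(g)\}
\]
is a subgroup. By \S\ref{ss:weil}, it equals $J(F)$ for an $F$-subgroup $J$ of
some $(W\rtimes G)^{[s]}$.

The affine action of $W\rtimes G$ on $W$ gives an algebraic action of $J$ on
$W^{[s]}$. The $J(F)$-orbit of $0$ is $\kappa^{-1}(c(G(F)))$. By
Proposition~\ref{prp:orbits} this orbit is locally closed. It is closed if $G$
is unipotent, because $J$ is then unipotent. Pulling back along the section of
$\kappa$ proves (1).

For (3), put $G'=H/V^{[r]}$. The $V^{[r]}$-torsor $H\to G'$ is trivial, so it
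has a regular section $s$ with $s(1)=1$. In particular $G'(F)=H(F)/V(F)$. Put
$v(a,b)=s(a)s(b)s(ab)^{-1}$. The group $\wt H/\ker\chi$ is a central extension
of $G'(F)$ by $\bT$. With respect to the section $a\mapsto(s(a),0)$, its
cocycle is
\[
 \omega_\chi(a,b)=\omega\bigl(s(a),s(b)\bigr)
 -\omega\bigl(v(a,b),s(ab)\bigr)+f\bigl(v(a,b)\bigr).
\]
Each term is a phase on $G'\times G'$.
\end{proof}

We call $(H/V^{[r]},\omega_\chi)$ an \emph{unfolding} of $(G,\omega)$ along
$V$. By Theorem~\ref{thm:unfolding}(1), we may apply (M1) to the set of genuine
characters of $\wt V$. This is the Fourier transform along $V$, and it gives
the following.

\begin{cor}\label{cor:step}
Every genuine factor representation of $\wt G$ has the form
$\Ind_{\wt H}^{\wt G}\tau$, where $\tau$ is inflated from a genuine
representation of an unfolding along $V$. The two representations have
isomorphic commutants.
\end{cor}

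\subsection{The choice of the vector group}
For commuting $g,h\in G(F)$, the commutator of their lifts to $\wt G$ is
\[
 \beta(g,h)=\omega(g,h)-\omega(h,g).
\]
It is invariant under conjugation, and $\beta(\cdot,h)$ is a character of the
centralizer of $h$. If $Z$ is a vector subgroup of $G$, the \emph{radical} of
$\beta$ on $Z$ is the kernel of
\begin{equation}\label{eq:b}
 b:Z(F)\longrightarrow\widehat Z,\qquad b(z)=\beta(z,\cdot).
\end{equation}
The components of $b$ are quasi-regular by Corollary~\ref{cor:linear}.

\begin{lem}\label{lem:isotropic}
Let $Z$ be a normal vector subgroup of $G$, and let $R$ be the radical of
$\beta$ on $Z$. For some $r$ there is a normal vector subgroup $V$ of $G^{[r]}$
with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item $V(F)$ is a cocompact subgroup of $R$. In particular, $\wt V$ is central
in $\wt Z$.
\item If $\phi:\bA^N\to Z$ is a morphism with $\phi(0)=0$ and
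$\phi(F^N)\subset R$, then $\phi(F^N)\subset V(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \S\ref{ss:weil}, we have $R=R'(F)$ for an $F$-subgroup $R'$ of some
$Z^{[r]}$. Let $V$ be the largest split subgroup of $(R')^\circ$. It is
commutative and killed by $p$, so it is a vector group. It is normalized by
$G(F)$, hence normal in $G^{[r]}$. In (2), the morphism $\phi^{[r]}$ maps the
affine space $(\bA^N)^{[r]}$ into $(R')^\circ$. Both assertions now follow from
\S\ref{ss:unipotent}.
\end{proof}

We say that $(G,\omega)$ is of \emph{Heisenberg type} if $U_G$ is a vector
group, possibly trivial, and the radical of $\beta$ on $U_G$ is compact. Note
that $(G,\omega)$ and $(G^{[r]},\omega)$ define the same central extension.

\begin{prp}\label{prp:progress}
Let $(G,\omega)$ be a twisted group. For some $r$ there is a normal vector
subgroup $V$ of $G^{[r]}$, with $\wt V$ commutative, such that every unfolding
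$(G',\omega')$ along $V$ satisfies one of the following:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item $d(G')<d(G)$;
\item $d(G')=d(G)$ and $\ell(G')<\ell(G)$;
\item $(G',\omega')$ is of Heisenberg type.
\end{enumerate}
\end{prp}

\begin{proof}
Put $U=U_G$ and $\ell=\ell(G)$, and let $\Lambda_j$ be the series defining
$\ell$. For any choice of $V$, an unfolding has the form $G'=H/V^{[s]}$ with
$H\subset G^{[r+s]}$. Then $d(G')=d(H)$ and $U_{G'}=U_H/V^{[s]}$. If (a) fails,
Lemma~\ref{lem:radical} gives
\begin{equation}\label{eq:subquotient}
 d(G')=d(G),\qquad U_{G'}(F)=U_H(F)/V(F)\subset U(F)/V(F).
\end{equation}

Suppose first that $\ell\geq2$. Let $Z$ be the Zariski closure of
$\Lambda_\ell$. It is normal in $G$, central in $U$, and killed by $p$. Since
$\Lambda_\ell$ is a verbal subgroup of $U(F)$, each of its elements is a value
of a word map $U^N\to Z$ whose values on rational points all lie in
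$\Lambda_\ell$. The variety $U^N$ is an affine space. Hence $Z$ is connected
and split, and so it is a vector group.

For $z\in Z(F)$, the character $\beta(\cdot,z)$ of $U(F)$ is killed by $p$. It
is therefore trivial on $\Lambda_2$, which contains $\Lambda_\ell$. Thus
$\Lambda_\ell$ lies in the radical of $\beta$ on $Z$. Take $V$ from
Lemma~\ref{lem:isotropic}. Part (2) of that lemma, applied to the word maps,
gives $\Lambda_\ell\subset V(F)$. If (a) fails, then (b) follows from
\eqref{eq:subquotient}.

Suppose now that $\ell\leq1$, so that $U$ is a vector group. Let $R$ be the
radical of $\beta$ on $U$, and take $V$ from Lemma~\ref{lem:isotropic} with
$Z=U$. Since $\wt V$ is central in $\wt U$, every stabilizer $H$ contains
$U^{[r+s]}$ as a split normal subgroup. If (a) fails, \eqref{eq:subquotient}
shows that $U_{G'}$ is the vector group $U^{[r+s]}/V^{[s]}$. Its commutator
form is induced by $\beta$, so its radical is the compact group $R/V(F)$. This
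is (c).
\end{proof}

The pair $(d,\ell)$ cannot decrease indefinitely in the lexicographic order.
Unfoldings of unipotent groups are unipotent. We therefore obtain the
following.

\begin{cor}\label{cor:terminate}
Every genuine factor representation of $\wt G$ is obtained, by finitely many
inductions as in Corollary~\ref{cor:step}, from a genuine representation of a
twisted group of Heisenberg type with isomorphic commutant. If $G$ is
unipotent, so are all the groups that occur.
\end{cor}

\section{The type I property and admissibility}\label{sec:typeI}

\subsection{Twisted groups of Heisenberg type}

\begin{prp}\label{prp:heisenberg}
Let $(G,\omega)$ be of Heisenberg type. Then every genuine unitary
representation of $\wt G$ is of type~I. If $G$ is unipotent, the irreducible
ones are admissible.
\end{prp}

\begin{proof}
Put $U=U_G$ and $Q=G/U$, so that $Q(F)=G(F)/U(F)$. Let $R$ be the radical of
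$\beta$ on $U$.

We first remove $U$. The map $b$ of \eqref{eq:b} is induced by a homomorphism
of algebraic groups $U^{[r]}\to\Ga^n$, so its image is closed. The annihilator
of the image is $R$. Hence $b$ induces a continuous bijective homomorphism from
$U(F)/R$ to its dual, which is an isomorphism by the open mapping theorem. By
(M3), each genuine character $\chi$ of $\wt R$ determines an irreducible
admissible representation $\rho_\chi$ of $\wt U$. Every representation of
$\wt U$ in which $\wt R$ acts by $\chi$ is a multiple of $\rho_\chi$.

Let $\pi$ be a genuine factor representation of $\wt G$. The dual of the
compact group $\wt R$ is discrete. By (M1), $\pi$ is induced from the open
stabilizer $\wt G_\chi\supset\wt U$ of some $\chi$. Put $\rho=\rho_\chi$. By
(M2), the inducing representation is $T\otimes\tau$, where $\tau$ is a genuine
representation of the central extension
\[
 E=(\wt G_\chi)^{\rho}
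 \quad\text{of the open subgroup}\quad
 \Gamma=\wt G_\chi/\wt U\subset Q(F).
\]
The commutants of $\pi$ and $\tau$ are isomorphic.

If $G$ is unipotent, then $Q(F)$ and $E$ are compact. If $\pi$ is also
irreducible, then $\tau$ is finite-dimensional, and $\pi|_{\wt U}$ is a finite
sum of representations $\rho_{\chi'}$. This proves the last assertion.

For the first assertion, (M4) allows us to assume that $G$ is connected. Then
$Q$ is quasi-reductive, and it remains to check the hypotheses of
Proposition~\ref{prp:base}. Every split torus of $Q$ is the isomorphic image of
a split torus $S$ of $G$, since its preimage is a split solvable group. Fix
such an $S$, and let $U_0$ be its centralizer in $U$.

We show that $\Gamma$ has finite index. For $x\in R$, the map
$a\mapsto axa^{-1}$ on $S(F)$ is given by Laurent polynomials and takes values
in the compact set $R$. It is therefore constant, so $R\subset U_0(F)$. The
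pairing $\beta$ on $S(F)\times U_0(F)$ is killed by $p$. Thus the group
$S(F)^p$ of $p$-th powers centralizes $\wt U_0$, and it fixes every character
of $\wt R$. Take $S$ maximal. The quotient $S(F)/S(F)^p$ is compact, so (S1)
and (S2) of the appendix give $Q(F)=C\,S(F)^p\,C$ for a compact set $C$. The
orbit of $\chi$ lies in the finite set $CC\chi$, as required.

We next consider lifts of tori, with $S$ again arbitrary. Choose $e=p^m$,
$m\geq1$, such that $e\omega=0$, and put
\[
 A=\{\mu(t^e):\mu\in X_*(S)\}.
\]
The elements of $A$ centralize $\wt U_0$ and fix $\chi$, and their lifts to
$\wt G$ commute. We must show that their lifts to $E$ commute. For this it
suffices to find commuting unitary operators $T_a$, $a\in A$, with
$T_a\rho(u)T_a^{-1}=\rho(aua^{-1})$.

Choose $\mu_0\in X_*(S)$ whose centralizer in $U$ is $U_0$. By
\cite[\S2.1]{CGP}, there is an $S$-stable decomposition
$U=U_-\times U_0\times U_+$ in which $\mu_0(t)^{\pm1}$ contracts $U_\pm(F)$.
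Since $\beta$ is continuous and invariant,
\begin{equation}\label{eq:orthogonal}
 \beta(U_+,U_+U_0)=0,\qquad \beta(U_-,U_-U_0)=0.
\end{equation}
Lemma~\ref{lem:splitting}(2) gives an $S(F)$-stable splitting over $U_+(F)$.
Let $\chi_+$ be the genuine character of $\wt U_+$ which is trivial on this
splitting. An element of $U_-(F)$ fixing $\chi_+$ lies in $R$, by
\eqref{eq:orthogonal}, and so it is trivial. Hence the stabilizer of $\chi_+$
in $\wt U$ is $\wt U_0\times U_+(F)$.

Let $\rho_0$ be an irreducible representation of $\wt U_0$ in which $\wt R$
acts by $\chi$. By (M1), the representation
\[
 \Ind_{\wt U_0\times U_+(F)}^{\wt U}(\rho_0\otimes1)
\]
is irreducible, so it is a model of $\rho$. Conjugation by $A$ preserves the
inducing subgroup and fixes the inducing representation. We may therefore put
\[
 (T_a\varphi)(u)=\delta(a)\,\varphi(a^{-1}ua),
\]
where $\delta$ is the positive character of $A$ that makes these operators
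unitary. They commute and have the required intertwining property. By
Proposition~\ref{prp:base}, $\tau$ is of type~I, and hence so is $\pi$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{again}{thm:twisted}
For every twisted group $(G,\omega)$, all genuine unitary representations of
$\wt G$ are of type~I.
\end{again}

\begin{proof}
It suffices to treat factor representations. For these, combine
Corollary~\ref{cor:terminate} with Proposition~\ref{prp:heisenberg}.
\end{proof}

\begin{again}{thm:main}
Let $F$ be a local field of characteristic $p>0$ and let $G$ be a group scheme
of finite type over $F$. Then $G(F)$ is of type~I.
\end{again}

\begin{proof}
We have already reduced to $F=\bF_p((t))$. If $G$ is affine, replace it by the
Zariski closure of $G(F)$ and apply Theorem~\ref{thm:twisted} with $\omega=0$.

In general, (M4) allows us to assume that $G$ is connected. By Chevalley's
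theorem, in the form \cite[Theorem~2]{Bri}, $G$ has an affine normal subgroup
scheme $L$ with $G/L$ proper. The image of $G(F)$ in the compact group
$(G/L)(F)$ is closed. Hence $G(F)/L(F)$ is compact, and we conclude by (M4).
\end{proof}

\begin{again}{thm:unipotent}
Let $F$ be a local field of characteristic $p>0$ and let $G$ be a unipotent
algebraic group over $F$. Then every irreducible unitary representation of
$G(F)$ is admissible.
\end{again}

\begin{proof}
We prove this for the irreducible genuine representations of any unipotent
twisted group. By Corollary~\ref{cor:terminate} and
Proposition~\ref{prp:heisenberg}, it is enough to show that
$\pi=\Ind_{\wt H}^{\wt G}\tau$ in Corollary~\ref{cor:step} is admissible
whenever $\tau$ is.

Let $K$ be a small compact open subgroup of $G(F)$, viewed inside $\wt G$.
Realize $\pi$ on sections of a Hilbert bundle over the orbit
$G(F)\chi\simeq G(F)/H(F)$. A $K$-fixed section is supported on characters that
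are trivial on $K\cap\wt V$. The genuine characters with this property form a
compact set. The orbit is closed by Theorem~\ref{thm:unfolding}(1), so it meets
this set in finitely many $K$-orbits. The $K$-orbit of $g\chi$ contributes the
vectors of $\tau$ fixed by $\wt H\cap g^{-1}Kg$. These form a
finite-dimensional space, and so $\pi^K$ is finite-dimensional.
\end{proof}

\appendix
\section{Central extensions of quasi-reductive groups}\label{app}

Let $Q$ be a connected quasi-reductive $F$-group with maximal split torus $S$,
and put $M=Z_Q(S)(F)$. Fix a positive system of roots. Let $N$ and
$\overline N$ be generated by the rational points of the positive and negative
root groups. We use the following structure theory, due to Bruhat and Tits for
reductive groups and to Solleveld \cite{Sol} for quasi-reductive groups.

\begin{enumerate}[label=(S\arabic*),leftmargin=3em]
\item The quotient $M/S(F)$ is compact. There is a proper homomorphism $\nu$
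from $M$ onto a lattice in $X_*(S)\otimes\mathbb Q$ with $\nu(\mu(t))=\mu$. We
write $M^+$ for the preimage of the closed positive chamber.
\item There is a compact open subgroup $K_0$ such that
$Q(F)=MNK_0=K_0M^+K_0$.
\item There are arbitrarily small open normal subgroups $K$ of $K_0$ with an
Iwahori decomposition:
\[
 K=(K\cap N)(K\cap M)(K\cap\overline N),
\]
where $m(K\cap N)m^{-1}\subset K$ and $m^{-1}(K\cap\overline N)m\subset K$ for
all $m\in M^+$.
\end{enumerate}

For $\Gamma=Q(F)$ and a split extension, the next proposition is proved in
\cite{Sol}. Our proof follows \cite{Ber} and \cite[\S\S3--4]{BZ}.

\begin{prp}\label{prp:base}
Let $\Gamma$ be an open subgroup of finite index in $Q(F)$, and let $E$ be a
central extension of $\Gamma$ by $\bT$. Suppose that there is an integer
$e\geq1$ such that, for every split torus $S'$ of $Q$, the elements $\mu(t^e)$
with $\mu\in X_*(S')$ lie in $\Gamma$ and have commuting lifts to $E$. Then all
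genuine unitary representations of $E$ are of type~I.
\end{prp}

\begin{proof}
By (M4), we may replace $\Gamma$ by its normal core and $e$ by a multiple. So
assume that $\Gamma$ is normal. Let $A^+$ be the monoid of elements $\mu(t^e)$
with $\mu\in X_*(S)$ dominant, and let $a_1,\ldots,a_l$ generate it. By (S1)
and Gordan's lemma, $M^+=A^+\Omega$ for a compact set $\Omega\subset M^+$,
which we choose to contain the $a_j$.

Let $K\subset\Gamma$ be as in (S3). Take it small enough for
Lemma~\ref{lem:splitting}(1) to apply to the compact set
$\Gamma\cap K_0\Omega^{\pm1}K_0$, and view it inside $E$. Let $e_K$ be its
normalized Haar measure. Let $\cH_K$ be the genuine Hecke algebra of $(E,K)$,
which is spanned by the elements $\Theta_g=e_Kge_K$ for $g\in E$. Up to a
scalar, $\Theta_g$ depends only on the image of $g$ in
$K\backslash\Gamma/K$.

We first describe $\cH_K$. By (S2), every element of $\Gamma$ has the form
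\begin{equation}\label{eq:cartan}
 bh,\qquad b=kak^{-1},\quad h=kmk'\in\Gamma,
\end{equation}
with $k,k'\in K_0$, $a\in A^+$ and $m\in\Omega$. Put
\[
 K'=K\cap kMNk^{-1},\qquad K''=K\cap k\overline Nk^{-1}.
\]
By (S3) we have $K=K'K''$, $bK'b^{-1}\subset K'$ and $h^{-1}K''h\subset K$. By
the choice of $K$, the two inclusions also hold in $E$; for the first, treat
the generators $ka_jk^{-1}$ one at a time. Therefore
\[
 \Theta_b\Theta_h=e_K\,b\,e_{K'}e_{K''}\,h\,e_K=\Theta_{bh}.
\]
This applies in particular to $h=ka_jk^{-1}$. It follows that the $l$ elements
$\Theta_{ka_jk^{-1}}$ generate a commutative algebra which contains $\Theta_b$
for all $b\in kA^+k^{-1}$. This algebra depends only on $kK$, and $h$ ranges
over a compact set. Hence
\begin{equation}\label{eq:hecke}
 \cH_K=\cC_1\Theta_{h_1}+\cdots+\cC_q\Theta_{h_q},
\end{equation}
where each $\cC_i$ is commutative and has $l$ generators.

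Next we show, by induction on $\dim Q$, that every irreducible smooth genuine
representation $\pi$ of $E$ is admissible. Let $b=\mu(t^e)$ be one of the
elements $ka_jk^{-1}$, with $\mu$ not central in $Q$. Put $M_\mu=Z_Q(\mu)(F)$,
and let $N_\mu$ be the group of elements contracted by $b$. Then
$N_\mu\subset\Gamma$, and we view $N_\mu$ inside $E$ by
Lemma~\ref{lem:splitting}(2). The coinvariants $\pi_{N_\mu}$ form a smooth
representation of the preimage of $M_\mu\cap\Gamma$. It is finitely generated,
since $M_\mu N_\mu$ is cocompact by (S2).

Suppose that $\pi_{N_\mu}\neq0$ for some such $b$, and choose an irreducible
quotient. The group $Z_Q(\mu)$ is quasi-reductive, as one sees by applying
\cite[Proposition~1.2.4]{CGP} to the maximal pseudo-reductive quotient of $Q$.
So the chosen quotient is admissible by induction. By Frobenius reciprocity,
$\pi$ embeds in the representation induced from it, which is admissible by
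cocompactness.

Suppose instead that all these coinvariants vanish. Let $v\in\pi^K$. Then $v$
is killed by averaging over some compact open subgroup $N_1$ of $N_\mu$. For
large $j$ we have $b^jN_1b^{-j}\subset K$, and so
\[
 \Theta_b^{\,j}v=e_Kb^jv=0.
\]
Now consider a generator $b$ which is central in $Q$. Taking commutators with a
lift of $b$ defines a character of $\Gamma$. It is trivial on each
$kA^+k^{-1}$, so by \eqref{eq:cartan} it has finite image. A power of the lift
is therefore central in $E$, and acts on $\pi$ by a scalar. Thus every
generator of every $\cC_i$ acts locally finitely on $\pi^K$. For $v\neq0$,
\eqref{eq:hecke} shows that $\pi^K=\cH_Kv$ is finite-dimensional. This
completes the induction.

Every simple $\cH_K$-module has the form $\pi^K$, and so has finite dimension
$n$. By Kazhdan's lemma \cite[\S4]{BZ}, a commutative subalgebra of
$\mathrm{Mat}_n(\bC)$ with $l$ generators has dimension at most
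$n^{2-\epsilon}$, where $\epsilon>0$ depends only on $l$. Burnside's theorem
and \eqref{eq:hecke} give $n^2\leq q\,n^{2-\epsilon}$. So $n$ is bounded by an
integer $n_K$ that depends only on $K$.

Finally we pass to unitary representations. The algebra $\cH_K$ has countable
dimension, so its Jacobson radical is nil. It has a faithful
$*$-representation, namely the genuine regular one, so $x^*x$ is nilpotent only
when $x=0$. The radical is therefore zero, and $\cH_K$ satisfies the polynomial
identities of $n_K\times n_K$ matrices. If $\pi$ is an irreducible genuine
unitary representation, then $\cH_K$ acts topologically irreducibly on $\pi^K$.
Hence $\dim\pi^K\leq n_K$ \cite[\S3.6]{Dix77}. Thus the genuine quotient of
$C^*(E)$ acts by compact operators in each of its irreducible representations,
and so it is of type~I.
\end{proof}

\begin{thebibliography}{GGM14}

\bibitem[BK73]{BK} L.~Baggett and A.~Kleppner,
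\emph{Multiplier representations of abelian groups},
J. Funct. Anal. \textbf{14} (1973), 299--324.

\bibitem[BE21]{BE} B.~Bekka and S.~Echterhoff,
\emph{On unitary representations of algebraic groups over local fields},
Represent. Theory \textbf{25} (2021), 508--526.

\bibitem[BH20]{BH} B.~Bekka and P.~de la Harpe,
\emph{Unitary representations of groups, duals, and characters},
Math. Surveys Monogr. 250, Amer. Math. Soc., 2020.

\bibitem[Ber74]{Ber} I.~N. Bernstein,
\emph{All reductive $\mathfrak p$-adic groups are of type I},
Funkcional. Anal. i Prilo\v zen. \textbf{8} (1974), no.~2, 3--6.

\bibitem[BZ76]{BZ} I.~N. Bernstein and A.~V. Zelevinsky,
\emph{Representations of the group $GL(n,F)$, where $F$ is a local
non-Archimedean field}, Russian Math. Surveys \textbf{31} (1976), no.~3, 1--68.

\bibitem[Bri17]{Bri} M.~Brion,
\emph{Some structure theorems for algebraic groups},
Proc. Sympos. Pure Math. 94, Amer. Math. Soc., 2017.

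\bibitem[CC]{CC} P.-E. Caprace and M.~Carter,
\emph{The type I dichotomy for two-step nilpotent locally compact groups},
preprint.

\bibitem[CGP15]{CGP} B.~Conrad, O.~Gabber and G.~Prasad,
\emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.

\bibitem[Dix57]{Dix57} J.~Dixmier,
\emph{Sur les repr\'esentations unitaires des groupes de Lie alg\'ebriques},
Ann. Inst. Fourier \textbf{7} (1957), 315--328.

\bibitem[Dix77]{Dix77} J.~Dixmier,
\emph{$C^*$-algebras}, North-Holland, 1977.

\bibitem[Duf82]{Duf} M.~Duflo,
\emph{Th\'eorie de Mackey pour les groupes de Lie alg\'ebriques},
Acta Math. \textbf{149} (1982), 153--213.

\bibitem[EK12]{EK} S.~Echterhoff and H.~Kl\"uver,
\emph{A general Kirillov theory for locally compact nilpotent groups},
J. Lie Theory \textbf{22} (2012).

\bibitem[ELN18]{ELN} S.~Echterhoff, K.~Li and R.~Nest,
\emph{The orbit method for the Baum--Connes conjecture for algebraic groups
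over local function fields}, J. Lie Theory \textbf{28} (2018).

\bibitem[GGM14]{GGM} O.~Gabber, P.~Gille and L.~Moret-Bailly,
\emph{Fibr\'es principaux sur les corps valu\'es hens\'eliens},
Algebr. Geom. \textbf{1} (2014), 573--612.

\bibitem[Gli61]{Gli} J.~Glimm,
\emph{Locally compact transformation groups},
Trans. Amer. Math. Soc. \textbf{101} (1961), 124--138.

\bibitem[Kat86]{Kato} K.~Kato,
\emph{Duality theories for the $p$-primary \'etale cohomology. I},
in: Algebraic and topological theories, Kinokuniya, Tokyo, 1986.

\bibitem[Laz55]{Laz} M.~Lazard,
\emph{Sur les groupes de Lie formels \`a un param\`etre},
Bull. Soc. Math. France \textbf{83} (1955), 251--274.

\bibitem[Mac58]{Mac} G.~W. Mackey,
\emph{Unitary representations of group extensions. I},
Acta Math. \textbf{99} (1958), 265--311.

\bibitem[Muk26]{Muk} S.~Mukherjee,
\emph{Plancherel decompositions and distinctions for
$\mathrm{Sp}_{2n}\backslash\mathrm{GL}_{2n+1}$ and
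$P(\mathrm{Sp}_{2n})\backslash\mathrm{GL}_{2n}$}, arXiv preprint, October 2026.

\bibitem[Oes84]{Oes} J.~Oesterl\'e,
\emph{Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$},
Invent. Math. \textbf{78} (1984), 13--88.

\bibitem[SV17]{SV} Y.~Sakellaridis and A.~Venkatesh,
\emph{Periods and harmonic analysis on spherical varieties},
Ast\'erisque \textbf{396} (2017).

\bibitem[Sol18]{Sol} M.~Solleveld,
\emph{Pseudo-reductive and quasi-reductive groups over non-archimedean local
fields}, J. Algebra \textbf{510} (2018), 331--392.

\bibitem[Tom59]{Tom} J.~Tomiyama,
\emph{On the projection of norm one in $W^*$-algebras. III},
T\^ohoku Math. J. \textbf{11} (1959), 125--129.

\end{thebibliography}
\end{document}
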